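\documentclass[oneside,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Sn}{\mathbb{S}_{n}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\pic}{\mathfrak{pic}}
\newcommand{\Sp}{\mathcal{S}p}
\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\RHom}{RHom}

\theoremstyle{plain}
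\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\calclayout

\begin{document}

\title{Chromatic Picard groups at primes $p>n+1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute Hopkins' Picard group of the $K(n)$-local category for all $p>n+1$. It is the direct sum of its algebraic approximation and an elementary abelian $p$-group of explicit rank.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$ and a height $n$. The spectra which are invertible under the $K(n)$-local smash product form, up to equivalence, an abelian group $\Pic(\Sp_{K(n)})$, first studied by Hopkins, Mahowald and Sadofsky \cite{HMS}. Their main tool is Morava $E$-theory. The completed $E$-homology of an invertible spectrum is a free $E_{*}$-module of rank one with a continuous action of the Morava stabilizer group $\G_{n}$, and this gives a comparison map
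\[
E_{*}^{\vee}\colon \Pic(\Sp_{K(n)}) \longrightarrow \Pic(E_{*}^{\vee}E)
\]
to a purely algebraic Picard group. Its kernel is the \emph{exotic Picard group} $\kappa_{n}$.

Pstr\k{a}gowski proved that the comparison map is an isomorphism when $2p-2>n^{2}+n$ \cite{Pst}. An argument of Goerss, recorded in the same paper, lowers the bound to $2p-2\geq n^{2}$ when $(p-1)\nmid n$. It uses a descent spectral sequence which was constructed by Heard, Mor, and Li and Zhang \cite{Hea,Mor,LZ}. More recently, Barthel, Schlank, Stapleton and Weinstein showed that for $n\geq 2$ and $p$ odd the comparison map is surjective, with target
\begin{equation}\label{eq:bssw}
\Pic(E_{*}^{\vee}E)\cong \Z_{p}^{2}\oplus \Z/(2p^{n}-2)
\end{equation}
\cite[Theorem A]{BSSW}. At odd primes it therefore remains to determine $\kappa_{n}$.

The group $\kappa_{n}$ is assembled from subquotients of $H^{2j(p-1)+1}(\G_{n},E_{2j(p-1)})$ for $j\geq 1$. The isomorphism theorems above apply when all of these lie beyond the cohomological dimension $n^{2}$, which forces $p$ to grow quadratically with $n$. Culver and Zhang studied the borderline case $2p-1=n^{2}$, and showed that the vanishing of $\kappa_{3}$ at $p=5$ would follow from a form of the chromatic vanishing conjecture \cite{CZ}. At height two the exotic groups are known at the primes $3$ and $2$ \cite{GHMR,BBGHPS}, and at height $p-1$ there is a bound on their descent filtration \cite{BLLLSZ}.

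Our main result determines the Picard group under a linear bound on the prime.

\begin{theorem}[\ref{thm:main}]\label{thm:intro}
Let $n\geq 2$ and $p>n+1$. Let $r(n,p)$ be the number of non-empty subsets of $\{1,3,\ldots,2n-3\}$ whose sum is divisible by $2p-2$. Then the comparison map is a split surjection with kernel $\kappa_{n}\cong(\Z/p)^{r(n,p)}$, so that
\[
\Pic(\Sp_{K(n)})\cong \Z_{p}^{2}\oplus\Z/(2p^{n}-2)\oplus(\Z/p)^{r(n,p)}.
\]
\end{theorem}

In other words, $\kappa_{n}\cong\bigoplus_{j\geq1}H^{2j(p-1)}(U(n-1);\F_{p})$ as an abelian group, and we give a basis. For example, $\kappa_{5}\cong\Z/7$ at $p=7$, and at $p=11$ the groups $\kappa_{6},\ldots,\kappa_{9}$ have ranks $1,3,6,13$. In the range of the theorem, the comparison map is an isomorphism exactly when $2p-2>(n-1)^{2}$. The formula fails for $(n,p)=(2,3)$, and the case $p\leq n+1$ is not settled here; see Remark \ref{rem:limit}.

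The heart of the proof is a computation of the cohomology groups in question. For $p>n+1$, the ring $H^{*}(\G_{n},\Z_{p})$ is exterior on classes $x_{1},x_{3},\ldots,x_{2n-1}$, by work of Dotto and Le Hung \cite{DLH}.

\begin{theorem}[\ref{thm:cohomology}]\label{thm:introcoh}
Let $n\geq3$, $p>n+1$ and $1\leq j\leq p-1$. Then $H^{*}(\G_{n},E_{2j(p-1)})$ is a free module over $\Lambda_{\F_{p}}(x_{1},x_{3},\ldots,x_{2n-3})$ on the Adams--Novikov class $\alpha_{j}$.
\end{theorem}

As in \cite{CZ}, we begin with Gross--Hopkins duality \cite{HG}, which leads to local cohomology of Lubin--Tate space. We show that this local cohomology agrees with the coherent cohomology of the whole stack of Zink's displays, which Lawson brought into homotopy theory \cite{Law}. The latter is the trace of a functor on representations of $\GL_{n}$ over the Witt vectors. This functor divides weights by $p$, so only a few small representations contribute. The argument is a relative of the method of Bendel, Nakano and Pillen for finite groups of Lie type \cite{BNP}, phrased in the language of categorical traces \cite{GKRV}.

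To settle the differentials and extensions, we lift the classes $x_{2i-1}$ to the stable cohomotopy of $B\G_{n}$, using the algebraic $K$-theory of $\Z_{p}$. Building exotic elements from the classifying space in this way is close in spirit to the $J$-construction of \cite{BBGHPS}. The exterior algebra in Theorem \ref{thm:introcoh} is the one that Hopkins' chromatic splitting conjecture predicts for $L_{K(1)}L_{K(n)}S^{0}$. For recent work on that conjecture, which we do not use, see \cite{BMRSSWZ,OAI}.

\section{Cohomology of the stack of displays}

Unless stated otherwise, $n\geq3$ and $p>n+1$. We take $E$ to be based on the Honda formal group over $k=\F_{p^{n}}$. Thus $\G_{n}=\Sn\rtimes\mathrm{Gal}(k/\F_{p})$, where $\Sn=\cO_{D}^{\times}$ and $D$ is the central division algebra over $\Q_{p}$ of invariant $1/n$. The group $\Sn$ is an orientable Poincar\'e duality group of dimension $n^{2}$ \cite{Laz}, and $H^{*}(\Sn,E_{t}/p)\cong k\otimes H^{*}(\G_{n},E_{t}/p)$. Cohomology of profinite groups is continuous, and tensor products over cochain algebras are derived.

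Let $W$ be the ring scheme of Witt vectors over $k$, with Frobenius $F$ and Verschiebung $V$. Put $G=\GL_{n}(W)$, an affine group scheme. We write matrices in blocks of sizes $1$ and $n-1$. Let $H$ be the scheme of quadruples $(a,b,c,d)$ of such blocks with $a$ and $d$ invertible. It has a unique group law for which
\[
\tau(a,b,c,d)=\begin{pmatrix}a&b\\ Vc&d\end{pmatrix},\qquad
\sigma(a,b,c,d)=\begin{pmatrix}Fa&pFb\\ c&Fd\end{pmatrix}
\]
are homomorphisms $H\to G$. The quotient $\cD=[G/H]$ for the action $h\cdot g=\tau(h)g\sigma(h)^{-1}$ is the stack of displays of rank $n$ and dimension $n-1$ \cite{Zin}. A representation $M$ of $H$ gives a vector bundle on $\cD$, with $\RG(\cD,M)=\RG(H,M\otimes\cO(G))$.

The simple representations of $G$ are the simple representations $L(\lambda)$ of $\GL_{n}$, indexed by dominant weights $\lambda\in\Z^{n}$. We write $|\lambda|$ for the sum of the coordinates and $L$ for the standard representation. Let $\omega$ and $Q$ be the standard representations of the two factors of $\GL_{1}\times\GL_{n-1}$, and let $Q^{(p)}$ be the Frobenius twist of $Q$. There are exact sequences of $H$-modules
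\begin{equation}\label{eq:hodge}
0\to\omega\to\tau^{*}L\to Q\to0,\qquad 0\to Q^{(p)}\to\sigma^{*}L\to\omega^{p}\to0,
\end{equation}
and on $\cD$ the matrix $g$ identifies $\sigma^{*}L$ with $\tau^{*}L$. We put
\[
\Theta=\omega^{n}\otimes{\det}^{-1},\qquad M^{\dagger}=M^{*}\otimes\Theta .
\]

Let $\cC$ be the derived $\infty$-category of complexes of $G$-modules with finite-dimensional total cohomology, and let $A=\RG(G,k)$. For a finite-dimensional $H$-module $M$ we consider the functor
\[
\Psi_{M}(X)=R\sigma_{*}(M\otimes\tau^{*}X).
\]
If $\Psi_{M}$ preserves $\cC$, we call a thick subcategory $\cC_{0}\subset\cC$ \emph{absorbing} if it is stable under $\Psi_{M}$ and every object of $\cC$ is sent into it by some power of $\Psi_{M}$. The first lemma holds for $G=\GL_{m}(W)$ with any $m$, and for any pair of homomorphisms $\tau,\sigma\colon H\to G$ of affine group schemes.

\begin{lemma}\label{lem:trace}
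Suppose that $\Psi_{M}$ preserves $\cC$.
\begin{enumerate}
\item If the zero subcategory is absorbing, then $\RG([G/H],M)=0$.
\item If a representation $X$ generates an absorbing subcategory and $A\to\RHom(X,X)$ is an equivalence, then matrix coefficients induce an equivalence
\[
\RG(H,M\otimes\tau^{*}X\otimes\sigma^{*}X^{*})\otimes_{A\otimes A}A\simeq\RG([G/H],M).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $\cO(G)$ as the ind-object formed by its finite-dimensional $G\times G$-submodules. Matrix coefficients give a map to it from the coend $\int^{X\in\cC}X\boxtimes X^{*}$. This map is an equivalence: the objects $Y\boxtimes Z^{*}$ generate, and the complex of maps from $Y\boxtimes Z^{*}$ to either side is $\RHom(Y,Z)$. Cohomology commutes with filtered colimits of representations, so
\[
\RG([G/H],M)\simeq\int^{X\in\cC}\RG(H,M\otimes\tau^{*}X\otimes\sigma^{*}X^{*})\simeq\int^{X\in\cC}\RHom(X,\Psi_{M}X).
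\]
The right side is the trace $\Tr(\Psi_{M})$ of $\Psi_{M}$ on $\mathrm{Ind}(\cC)$. Recall that the trace preserves colimits and is cyclically invariant \cite{GKRV}.

Let $\cC_{0}$ be absorbing, let $\cC_{r}$ consist of the objects $X$ with $\Psi_{M}^{r}X\in\cC_{0}$, and let $e_{r}$ be the colocalization onto $\mathrm{Ind}(\cC_{r})$. The colimit of the $e_{r}$ is the identity. The cofibre $f$ of $e_{r}\to e_{r+1}$ satisfies $fe_{r}=0$ and $e_{r}\Psi_{M}f\simeq\Psi_{M}f$. Hence $\Tr(\Psi_{M}f)\simeq\Tr(\Psi_{M}fe_{r})=0$, and so $\Tr(\Psi_{M}e_{0})\simeq\Tr(\Psi_{M})$. Thus the coend may be taken over $\cC_{0}$, which proves (1). In case (2), $\cC_{0}$ is the category of perfect $A$-modules, and the coend over it is the Hochschild homology displayed in the statement.
\end{proof}

For an algebraic group $Y$ defined over $\Z$, let $Y^{\sharp}$ be the kernel of $F$ on $Y(W)$. Let $P\subset\GL_{n}$ be the block upper triangular subgroup, with Lie algebra $\fp$. It is a quotient of $H$ through $\tau$.

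\begin{lemma}\label{lem:sharp}
Let $Y$ be $\G_{a}^{m}$, $\GL_{m}$ or $P$, and let $X$ be a representation of $Y$. Then $H^{*}(Y^{\sharp},X)\cong H^{*}(\Lie Y,X)$, compatibly with products and with the action of the diagonal torus.
\end{lemma}

\begin{proof}
The group $\G_{a}^{\sharp}$ is the divided power hull of zero in $\G_{a}$, compatibly with the action of scalars \cite[\S3.2]{Dri}. For $x,y\in\G_{a}^{\sharp}$ we have $xy=[x_{0}]y$. It follows that $Y^{\sharp}$ is the divided power hull of the identity in $Y$. By the Poincar\'e lemma, its de Rham complex is a resolution of $k$. The terms are injective $Y^{\sharp}$-modules, as they are free over $\cO(Y^{\sharp})$ on invariant forms. Tensoring with $X$ and taking invariants gives the Chevalley--Eilenberg complex.
\end{proof}

We factor $\sigma$ as $H\xrightarrow{\pi}H'\xrightarrow{\phi}G$, where $H'$ is the same scheme of quadruples and
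\[
\pi(a,b,c,d)=(Fa,Fb,c,Fd),\qquad\phi(a,b,c,d)=\begin{pmatrix}a&pb\\ c&d\end{pmatrix}.
\]
The group law of $H'$ comes from multiplying the latter matrices while remembering $b$. The map $\pi$ is a quotient map with kernel $P^{\sharp}$, so $R^{*}\pi_{*}X=H^{*}(\fp,X)$ for a $P$-module $X$. Since $\pi$ is the Frobenius on the diagonal torus, the weights of $H^{*}(\fp,X)$ are $p$ times the weights of the $H'$-module $R^{*}\pi_{*}X$.

The kernel of $\phi$ is $(\G_{a}^{n-1})^{\sharp}$, and its image is the preimage of the block lower triangular subgroup $\bar{P}$. On $\GL_{n}/\bar{P}=\PP^{n-1}$, the module $\omega$ corresponds to $\cO(1)$ and $Q\otimes\omega^{-1}$ to $\Omega^{1}$. The simple $H'$-modules are inflated from $\GL_{1}\times\GL_{n-1}$, and for such a module $\xi$ Lemma \ref{lem:sharp} gives a spectral sequence
\begin{equation}\label{eq:phi}
H^{s}(\PP^{n-1},\Omega^{i}\otimes\xi)\Rightarrow R^{s+i}\phi_{*}\xi .
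\end{equation}

Let $M$ be a finite-dimensional $P$-module. We write $\lambda\to_{M}\lambda'$ if $L(\lambda')$ is a composition factor of $H^{*}(\PP^{n-1},\Omega^{i}\otimes\xi)$, for some $i$ and some composition factor $\xi$ of $R^{*}\pi_{*}(L(\lambda)\otimes M)$. By the above, $\Psi_{M}$ preserves $\cC$, and $\Psi_{M}L(\lambda)$ lies in the thick subcategory generated by the $L(\lambda')$ with $\lambda\to_{M}\lambda'$.

\begin{lemma}\label{lem:arrows}
Let $\lambda^{*}$ denote the highest weight of $L(\lambda)^{*}$.
\begin{enumerate}
\item We have $\lambda\to_{M}\lambda'$ if and only if $\lambda^{*}\to_{M^{\dagger}}\lambda'^{*}$.
\item If $\lambda\to_{M}\lambda'$, then there is a weight $p\nu$ of $L(\lambda)\otimes M\otimes\Lambda^{*}\fp^{*}$ such that $|\lambda'|=|\nu|$ and $\min\nu\leq\min\lambda'\leq\max\lambda'\leq\max\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
The top exterior power of $\fp$ is $\Theta$. Hence $H^{*}(\fp,X^{\dagger})$ is dual to $H^{*}(\fp,X)$ as a module over the torus. Composition factors are determined by characters, so (1) follows from Serre duality on $\PP^{n-1}$.

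For (2), pull back to the flag variety. Then $L(\lambda')$ occurs in the cohomology of a line bundle of weight $\nu-\gamma$, where $\nu$ is a weight of $\xi$ and $\gamma$ is a sum of distinct positive roots. Let $\rho$ be the half-sum of the positive roots. By strong linkage \cite[II.6.13]{Jan}, we have $\lambda'+\rho\leq w(\nu-\gamma+\rho)$ for some permutation $w$. Since $w(\rho-\gamma)\leq\rho$, the weight $\lambda'$ is dominated by the decreasing rearrangement of $\nu$.
\end{proof}

\begin{prop}\label{prop:absorb}
\leavevmode
\begin{enumerate}
\item For $M=k$ and $M=\Theta$, the trivial representation generates an absorbing subcategory. For $M=(\omega^{p-1})^{\dagger}$, so does $L^{*}$.
\item Let $1\leq j\leq p-2$, and let $M$ be $\omega^{j(p-1)-1}\otimes Q$ or $\omega^{j(p-1)-1}\otimes Q^{(p)}$. Then $\RG(\cD,M^{\dagger})=0$.
\end{enumerate}
\end{prop}

\begin{proof}
A weight of $\Lambda^{*}\fp^{*}$ has sum zero, first coordinate in $[1-n,0]$, and other coordinates in $[2-n,n-1]$. Suppose that all weights of $M$ have non-negative coordinates and sum $e(p-1)$. If $\lambda\to_{M}\lambda'$, then Lemma \ref{lem:arrows} gives
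\[
|\lambda'|-e=\frac{|\lambda|-e}{p},\qquad\min\lambda'\geq\frac{\min\lambda-(n-1)}{p}.
\]
So a chain of arrows starting at $\lambda$ has bounded length unless $|\lambda|=e$. Along a chain, the smallest coordinate increases strictly until it is non-negative, and then it stays non-negative. Thus every long enough chain from $\lambda$ reaches the partitions of $e$ and remains there. Taking $e=0,1$ and dualizing proves (1).

In (2) we have $e=j$ in the first case and $e=j+1$ in the second. It is enough to show that there is no chain of two arrows starting at a partition $\lambda$ of $e$. Indeed, the zero subcategory is then absorbing for $M^{\dagger}$ as well, and Lemma \ref{lem:trace} applies.

We first show that an arrow can only start at the one-row partition $(e)$. We have
\[
H^{*}(\fp,L(\lambda)\otimes M)=\Ext^{*}_{U\gl_{n}}(U\gl_{n}\otimes_{U\fp}M^{*},L(\lambda)).
\]
The Capelli elements of $U\gl_{n}$ are central, and they act on a highest weight module of weight $\mu$ by scalars which determine the multiset of residues $\mu_{i}-i$ modulo $p$. They also act by the corresponding scalars on $L(\lambda)$. Note that $\fp$ acts trivially on $Q^{(p)}$. So if the $\Ext$ group is non-zero, the numbers $\lambda_{i}-i$ agree modulo $p$, in some order, with
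\[
j,\,-2,\ldots,-(n-1),\,-n-1\qquad\text{or}\qquad j,\,-2,\ldots,-n
\]
in the first and second case respectively. The $\lambda_{i}-i$ are distinct, lie in $[-n,e-1]$, and have the same sum as the relevant list. They therefore arise from the list by adding multiples of $p$ with total zero. Only the entry $j$ can be lowered, and only by $p$.

In the first case $j$ must be lowered and $-n-1$ must be raised, so nothing else changes. Then $j-p$ lies in $[-n,-2]$, and distinctness forces $j-p=-n$. In the second case either nothing changes, or $j$ is lowered and one entry $-a$ is raised, and distinctness forces $j-p=-a$. In all cases $-2,\ldots,-n$ occur among the $\lambda_{i}-i$, so $\lambda=(e)$.

It remains to exclude $(e)\to_{M}(e)$. Let $p\nu$ be a weight of $L((e))\otimes M\otimes\Lambda^{*}\fp^{*}$. Its first coordinate is at most $e+j(p-1)-1$. Its other coordinates are at most $j+n$ in the first case and $j+n+p$ in the second. These bounds are less than $pe$, because $j(p-1)>n$. Hence $\max\nu<e$, and Lemma \ref{lem:arrows}(2) applies.
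\end{proof}

Let $B=\RG(\cD,\cO)$, augmented by evaluation at a $k$-point of $G$.

\begin{prop}\label{prop:cells}
\leavevmode
\begin{enumerate}
\item There is an equivalence of $B$-modules $\RG(\cD,\Theta)\simeq B[1-n]$.
\item Let $N=\RG(\cD,(\omega^{p-1})^{\dagger})[3n-3]$. Then $H^{s}(k\otimes_{B}N)$ is one-dimensional if $s\geq0$ and $s\equiv0,1$ modulo $2n-2$, and is zero otherwise.
\end{enumerate}
\end{prop}

\begin{proof}
Put $C=\RG(H,k)$ and $C'=\RG(H',k)$. We have $\mathrm{End}(L)=k\oplus\mathfrak{sl}_{n}$, and the Casimir element acts on $\mathfrak{sl}_{n}$ by the unit $2n$. So $H^{*}(G^{\sharp},\mathfrak{sl}_{n})=0$ and $A\simeq\RHom(L^{*},L^{*})$. Lemma \ref{lem:trace} and Proposition \ref{prop:absorb} now give $B\simeq C\otimes_{A\otimes A}A$, and then
\begin{align*}
\RG(\cD,\Theta)&\simeq B\otimes_{C}\RG(H,\Theta),\\
N&\simeq B\otimes_{C}\RG(H,\Theta\otimes\omega^{1-p}\otimes\tau^{*}L^{*}\otimes\sigma^{*}L)[3n-3].
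\end{align*}

Write $\fp=\mathfrak{l}\oplus\mathfrak{u}$ for the Levi decomposition. The weights of $\Lambda^{s}\mathfrak{u}^{*}\otimes\Lambda^{*}\mathfrak{l}^{*}$ have first coordinate $-s$, where $0\leq s\leq n-1$, and only weights divisible by $p$ contribute to cohomology. This has three consequences.
\begin{itemize}
\item $H^{*}(\fp,k)=H^{*}(\mathfrak{l},k)$, and all its weights are zero.
\item $H^{*}(\fp,\Theta)$ is free over $H^{*}(\fp,k)$ on one class of degree $n-1$ and weight zero.
\item $H^{*}(\fp,\Theta\otimes\omega^{1-p}\otimes Q^{*})=0$, as the first coordinates lie in $[1-p,n-p]$.
\end{itemize}
The class in the second item spans the lowest cohomology of $R\pi_{*}\Theta$. It therefore comes from $H^{n-1}(H,\Theta)$, and multiplication by it is an equivalence $R\pi_{*}k\to R\pi_{*}\Theta[n-1]$. This proves (1).

By the third item and \eqref{eq:hodge}, we may replace $\tau^{*}L^{*}$ by its quotient $\omega^{-1}$ in the formula for $N$. By the second, we may then trade $\Theta$ for a shift. What remains is the $H$-module $\pi^{*}Y$, where $Y=\omega^{-1}\otimes\phi^{*}L$. By the first item, $R\pi_{*}k$ lies in the thick subcategory generated by $k$, so the projection formula gives $\RG(H,\pi^{*}Y)\simeq C\otimes_{C'}\RG(H',Y)$. Altogether
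\[
N\simeq B\otimes_{C'}\Phi,\qquad\Phi=\RG(H',Y)[2n-2].
\]

We now use \eqref{eq:phi}. The bundle $\Omega^{i}(-1)$ is acyclic for $i<n-1$, and $\Omega^{n-1}(-1)$ has cohomology $L^{*}$ in degree $n-1$. Hence $R\phi_{*}\omega^{-1}\simeq L^{*}[2-2n]$, and $\Phi\simeq A$ as an $A$-module. Similarly, $R^{*}\phi_{*}k$ is the Hodge cohomology ring $k[z]/(z^{n})$ of $\PP^{n-1}$, with $z$ in degree two and trivial action. So $R\phi_{*}k$ lies in the thick subcategory generated by $k$, and its underlying algebra is $\bar{C}=k\otimes_{A}C'$. We obtain
\[
k\otimes_{B}N\simeq k\otimes_{\bar{C}}(k\otimes_{A}\Phi)\simeq k\otimes_{\bar{C}}k.
\]
Finally, $\Tor_{2r+\epsilon}^{k[z]/(z^{n})}(k,k)$ is one-dimensional and lies in total degree $r(2n-2)+\epsilon$, for $r\geq0$ and $\epsilon=0,1$. The Eilenberg--Moore differentials raise the total degree and lower the homological degree, so they vanish.
\end{proof}

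\section{Duality with Lubin--Tate space}

Let $v_{1}$ be the section of $\omega^{p-1}$ on $\cD$ given by the composite
\begin{equation}\label{eq:hasse}
\omega\to\tau^{*}L\cong\sigma^{*}L\to\omega^{p}.
\end{equation}
It is invertible exactly when the lower right block of $g$ is, and a display is nilpotent exactly when $v_{1}$ is. By the theorem of Zink and Lau, nilpotent displays are equivalent to formal $p$-divisible groups \cite{Zin,Lau}. After Cartier duality, this identifies the formal completion of $\cD$ along $v_{1}=0$ with the stack of one-dimensional $p$-divisible groups of height $n$ whose formal part has height at least two; see \cite[\S3]{Law}. Here $L$ is the contravariant Dieudonn\'e module, $\omega$ is the line of invariant differentials, and $v_{1}$ is the Hasse invariant.

Let $\cD=\cD_{1}\supset\cD_{2}\supset\cdots\supset\cD_{n}$ be the filtration by formal height, so that $\cD_{h+1}$ is cut out in $\cD_{h}$ by the section $v_{h}$ of $\omega^{p^{h}-1}$. By Lubin--Tate theory, $v_{1},\ldots,v_{h-1}$ have independent differentials along $\cD_{h}$. They thus form a regular sequence on the pro-smooth scheme $G$. The formal completion along $\cD_{n}$ is $[\mathrm{Spf}\,R/\Sn]$, where $R=E_{0}/p$, and on it $\omega^{a}$ corresponds to $E_{2a}/p$. We write $\fm$ for the maximal ideal of $R$.

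\begin{lemma}\label{lem:strata}
For $1\leq h<n$ and all integers $a$, we have $\RG(\cD_{h}\setminus\cD_{h+1},\omega^{a}\otimes{\det}^{-1})=0$.
\end{lemma}

\begin{proof}
We may extend scalars to $\bar{k}$. Put $m=n-h$. We claim that the stratum is the classifying stack of a group $(\mathbb{S}_{h}\times\GL_{m}(\Z_{p}))\ltimes U$, where
\[
H^{i}(U,\bar{k})\cong\Lambda^{i}\big((\bar{k}^{m})^{\oplus(h-1)}\big)
\]
as a $\GL_{m}(\Z_{p})$-module, and that our line bundle restricts to the determinant on $\GL_{m}(\Z_{p})\ltimes U$.

Suppose that $h\geq2$. A $p$-divisible group in the stratum is fpqc locally the product of $(\Q_{p}/\Z_{p})^{m}$ and the Honda group $\mathcal{H}$ of height $h$. So $U=\mathrm{Hom}(\Z_{p}^{m},T_{p}\mathcal{H})$. Its Cartier dual $\Z_{p}^{m}\otimes\mathcal{H}^{\vee}$ is a smooth formal group of dimension $m(h-1)$. Representations of $U$ are discrete modules over the ring of functions on this formal group, which gives the formula for $H^{*}(U,\bar{k})$. The claim about the line bundle holds because $L$ is contravariant.

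Suppose that $h=1$, and write $g=(g_{ab})$ in blocks, with $g_{22}$ invertible. The operators $pF$ and $V$ are $V$-adically contracting. Hence the equation
\[
\beta=(g_{11}\,pF\beta+g_{12})(g_{21}\,pF\beta+g_{22})^{-1}
\]
has a unique solution, and acting by $(1,\beta,0,1)^{-1}$ makes $g_{12}=0$. The equation $\gamma=g_{22}^{-1}((V\gamma)g_{11}-g_{21})$ then has a unique solution, and acting by $(1,0,\gamma,1)^{-1}$ makes $g$ block diagonal. If $(a,b,c,d)$ carries one such matrix $g$ to another $g'$, then $bg_{22}=g'_{11}\,pFb$ and $(Vc)g_{11}=g'_{22}c$, so $b=c=0$. By Lang's theorem, the stratum is the classifying stack of $\Z_{p}^{\times}\times\GL_{m}(\Z_{p})$. We let $\GL_{m}(\Z_{p})$ act on the second block by the dual of the standard representation, and the claim holds with $U$ trivial.

By the Hochschild--Serre spectral sequence, it now suffices to show that $\GL_{m}(\Z_{p})$ has no cohomology with coefficients in $M=\det\otimes\Lambda^{i}((\bar{k}^{m})^{\oplus(h-1)})$. Apply Lemma \ref{lem:trace} with both groups equal to $\GL_{m}(W)$, with $\tau=\mathrm{id}$ and $\sigma=F$. The quotient stack is $B\GL_{m}(\Z_{p})$, again by Lang's theorem. The weights of $M$ have sum $m+i$ and coordinates at most $h$. By Lemma \ref{lem:sharp}, any composition factor $L(\lambda')$ of the cohomology of $\Psi_{M}L(\lambda)$ satisfies
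\[
\max\lambda'\leq\frac{\max\lambda+n-1}{p},\qquad|\lambda'|=\frac{|\lambda|+m+i}{p}.
\]
After enough iterations, the first relation forces all coordinates to be non-positive, while the second forces their sum to be positive. So the zero subcategory is absorbing.
\end{proof}

\begin{prop}\label{prop:duality}
For all integers $a$ and $s$, the group $H^{s}(\Sn,E_{2a}/p)$ is Pontryagin dual to $H^{n^{2}+n-1-s}(\cD,(\omega^{a})^{\dagger})$. This duality is compatible with multiplication by classes in $H^{*}(\cD,\omega^{b})$, for every $b$.
\end{prop}

\begin{proof}
Let $M=(\omega^{a})^{\dagger}$ and $1\leq h<n$. Up to a shift, the cofibre of the map of local cohomology complexes $\RG_{\cD_{h+1}}(M)\to\RG_{\cD_{h}}(M)$ is the cohomology of $M/(v_{1}^{\infty},\ldots,v_{h-1}^{\infty})$ on the complement of $\cD_{h+1}$. Filtering by pole order exhibits this sheaf as a union of iterated extensions of line bundles $\omega^{b}\otimes\det^{-1}$ on the stratum. So the cofibre vanishes by Lemma \ref{lem:strata}, and
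\[
\RG(\cD,M)\simeq\RG_{\cD_{n}}(M)\simeq\RG\big(\Sn,H^{n-1}_{\fm}(R)\otimes M\big)[1-n].
\]
The Kodaira--Spencer isomorphism identifies $\Omega^{1}_{R/k}$ with $\omega\otimes Q^{*}$, and hence $\Omega^{n-1}_{R/k}$ with $\Theta$; compare \cite{HG}. The residue pairing then identifies $H^{n-1}_{\fm}(R)\otimes M$ equivariantly with the Pontryagin dual of $E_{2a}/p$. We conclude by Poincar\'e duality for $\Sn$. Every step is linear over the indicated classes.
\end{proof}

\begin{cor}\label{cor:reduce}
\leavevmode
\begin{enumerate}
\item The maps $H^{*}(B)\to H^{*}(\Sn,R)\to H^{*}(\Sn,k)$ are isomorphisms.
\item For $1\leq j\leq p-2$, multiplication by $v_{1}$ is an isomorphism
\[
H^{*}(\Sn,E_{2j(p-1)}/p)\to H^{*}(\Sn,E_{2(j+1)(p-1)}/p).
\]
\end{enumerate}
\end{cor}

\begin{proof}
We have $H^{0}(B)=k$, since $G$ is integral and the open stratum is geometrically a classifying stack. By Propositions \ref{prop:cells}(1) and \ref{prop:duality}, the dual of $H^{n^{2}-*}(\Sn,R)$ is a free $H^{*}(B)$-module on one generator of degree zero. In the decomposition
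\[
H^{*}(\Sn,R)=H^{*}(\Sn,k)\oplus H^{*}(\Sn,\fm),
\]
the second summand is an $H^{*}(B)$-submodule. It vanishes in degree $n^{2}$, because there the whole group and the first summand are both one-dimensional. Its dual is thus a quotient of the free module in which the generator dies, so it is zero. By Poincar\'e duality, $H^{*}(\Sn,k)$ is now free over $H^{*}(B)$ on a generator of degree zero. This proves (1).

For (2), tensor \eqref{eq:hasse} with $\omega^{j(p-1)-1}$. By \eqref{eq:hodge}, the cokernel of the first map and the kernel of the second are the two bundles of Proposition \ref{prop:absorb}(2). So $v_{1}\colon(\omega^{(j+1)(p-1)})^{\dagger}\to(\omega^{j(p-1)})^{\dagger}$ is an isomorphism on cohomology, and Proposition \ref{prop:duality} applies.
\end{proof}

\section{Stable cohomotopy of the stabilizer group}

Let $Y$ be a bounded below spectrum whose homotopy groups are finitely generated $\Z_{p}$-modules, and let $\Gamma$ be a compact $p$-adic Lie group. We write $Y^{B\Gamma}$ for the global sections of the $p$-completed constant sheaf $Y$ on the pro\'etale classifying site of $\Gamma$. It is the limit over $r$ of the colimit, over open normal subgroups $U$, of the spectra $(\tau_{\leq r}Y/p^{r})^{B(\Gamma/U)}$. There is an Atiyah--Hirzebruch spectral sequence $H^{s}(\Gamma,\pi_{t}Y)\Rightarrow\pi_{t-s}Y^{B\Gamma}$.

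The groups $K_{*}(\Z_{p};\Z/p)$ and $K_{*}(\Z/p^{r};\Z/p)$ are finite in each degree, and the former is the limit of the latter \cite{Pan}. The tower is therefore pro-constant in each degree. So for $Y'$ with finitely many non-zero homotopy groups, all finite $p$-groups, the spectrum of maps $K(\Z_{p})\to Y'$ is the colimit of the spectra of maps $K(\Z/p^{r})\to Y'$. Consequently, a map of spectra $f\colon K(\Z_{p})\to Y$ and a continuous representation $X$ of $\Gamma$ on a finite free $\Z_{p}$-module determine a class $f(X)\in\pi_{0}Y^{B\Gamma}$. It is natural in $Y$ and $\Gamma$, and additive in $X$.

By Lazard's theorem \cite{Laz}, $H^{*}(\GL_{N}(\Z_{p}),\Q_{p})\cong H^{*}(\gl_{N},\Q_{p})$ is exterior on primitive classes $\eta_{1},\ldots,\eta_{N}$. We normalize $\eta_{i}$, of degree $2i-1$, to be the suspension of the $i$-th de Rham Chern class, as in \cite{HK}. It restricts to zero on $\gl_{N}$ for $N<i$. If $Y=\Sigma^{2i-1}H\Z_{p}$, then additivity shows that on the standard representations $f$ is rationally a fixed multiple of $\eta_{i}$.

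Let $\ell$ be the $p$-complete connective Adams summand, and let $\mathsf{j}$ be the fibre of $\psi-1\colon\ell\to\Sigma^{2p-2}\ell$, the connective image of $J$ spectrum. There is an equivalence of spectra
\[
K(\Z_{p})^{\wedge}_{p}\simeq\mathsf{j}\oplus\Sigma\mathsf{j}\oplus\Sigma^{3}ku_{p}
\]
\cite{BM,Rog}. For $2\leq i\leq p-2$, let $f_{i}\colon K(\Z_{p})\to\Sigma^{2i-1}\ell$ be the projection to the corresponding summand of $\Sigma^{3}ku_{p}$, and let $\bar{f}_{i}$ be its composite with $\ell\to H\Z_{p}$. Then $\bar{f}_{i}$ identifies $\pi_{2i-1}K(\Z_{p})^{\wedge}_{p}$ with $\Z_{p}$.

\begin{lemma}\label{lem:regulator}
For $2\leq i\leq p-2$, the class $\bar{f}_{i}$ is rationally $a_{i}p^{-i}\eta_{i}$, where $a_{i}\neq0$ and $a_{i}^{-1}\in\Z_{p}$.
\end{lemma}

\begin{proof}
Evaluating $\eta_{i}$ on Hurewicz images gives the $p$-adic Borel regulator $b\colon K_{2i-1}(\Z_{p})\to\Q_{p}$. Huber and Kings prove that $b$ is the syntomic regulator, and that $\exp\circ b$ is the \'etale Chern class $c_{i}$, where $\exp\colon\Q_{p}\to H^{1}(\Q_{p},\Q_{p}(i))$ is the Bloch--Kato exponential \cite[Theorem 1.3.2]{HK}. In our range of $i$, the lattice $H^{1}(\Q_{p},\Z_{p}(i))$ is $\exp(p^{i}\Z_{p})$ by \cite[Theorem 4.2]{BK}. The map $c_{i}$ extends to a $\Z_{p}$-linear map from $\pi_{2i-1}K(\Z_{p})^{\wedge}_{p}$ to this lattice. Hence
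\[
b(\gamma)\in p^{i}\,\bar{f}_{i}(\gamma)\,\Z_{p}\qquad\text{for all }\gamma\in K_{2i-1}(\Z_{p}).
\]
As $\bar{f}_{i}(\gamma)=a_{i}p^{-i}b(\gamma)$, it is enough to find $\gamma$ with $b(\gamma)\neq0$.

Let $\zeta\neq1$ be a $(p-1)$-st root of unity. The syntomic regulator of Beilinson's cyclotomic element for $\zeta$ is a non-zero multiple of the $p$-adic polylogarithm $\mathrm{Li}_{i}(\zeta)$ \cite[Theorem 1.12]{BdJ}. Moreover, $p^{-i}\mathrm{Li}_{i}(\zeta)$ is integral, and modulo $p$ it is a unit times $\sum_{a=1}^{p-1}\zeta^{a}/a^{i}$ \cite[Corollary 2.2]{Bes}. This polynomial in $\zeta$ has degree $p-1$ and vanishes at $0$ and $1$. So it is non-zero at some other element of $\F_{p}$.
\end{proof}

The splitting $D\otimes\bar{\Q}_{p}\cong M_{n}(\bar{\Q}_{p})$ and Lazard's theorem give classes $\eta_{i}\in H^{2i-1}(\Sn,\Q_{p})$, which vanish for $i>n$.

\begin{lemma}\label{lem:volume}
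The class $p^{-n(n+1)/2}\eta_{1}\cdots\eta_{n}$ generates $H^{n^{2}}(\Sn,\Z_{p})\cong\Z_{p}$.
\end{lemma}

\begin{proof}
Let $\mathrm{vol}$ be the wedge product of the matrix entries on $M_{n}$. Over $\mathbb{C}$, the classes $(2\pi\sqrt{-1})^{-i}\eta_{i}$ are exterior generators of $H^{*}(U(n);\Z)$. The integral of $\mathrm{vol}$ over $U(n)$ has absolute value $\prod_{i=1}^{n}(2\pi)^{i}/(i-1)!$ \cite{Mac}. Hence $\eta_{1}\cdots\eta_{n}=\pm\prod_{i}(i-1)!\cdot\mathrm{vol}$, which is a $p$-adic unit times $\mathrm{vol}$.

The reduced trace form of $\cO_{D}$ has discriminant $p^{n(n-1)}$. So the value of $\mathrm{vol}$ on a basis of $p\cO_{D}$ has valuation $n^{2}+n(n-1)/2$. For the uniform group $U=1+p\cO_{D}$, Lazard's isomorphism refines to $H^{*}(U,\Z_{p})\cong H^{*}(p\cO_{D},\Z_{p})$ \cite[Theorems 3.1.1 and 3.3.3]{HKN}. Thus $H^{n^{2}}(U,\Z_{p})$ is generated by $p^{-n^{2}-n(n-1)/2}\,\mathrm{vol}$. In the top degree corestriction is an isomorphism, so restriction from $\Sn$ sends a generator to $[\Sn:U]$ times a generator. This index has valuation $n(n-1)$, and the claim follows.
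\end{proof}

\begin{prop}\label{prop:lifts}
There are classes $\chi_{i}\in\pi_{1-2i}(S_{p}^{B\G_{n}})$, for $1\leq i\leq n$, whose Hurewicz images $x_{2i-1}$ satisfy
\[
H^{*}(\G_{n},\Z_{p})\cong H^{*}(\Sn,\Z_{p})\cong\Lambda_{\Z_{p}}(x_{1},x_{3},\ldots,x_{2n-1}).
\]
\end{prop}

\begin{proof}
Let $X=\cO_{D}$, on which $\Sn$ acts by left multiplication and the Galois group acts by ring automorphisms. The pullback of $\eta_{i}$ to $\Sn$ along this representation is $n\eta_{i}$. Put
\[
x_{1}=p^{-1}\log\det X,\qquad x_{2i-1}=\bar{f}_{i}(X)\quad(2\leq i\leq n).
\]
By Lemmas \ref{lem:regulator} and \ref{lem:volume}, the integral class $x_{1}x_{3}\cdots x_{2n-1}$ on $\Sn$ is $a_{2}\cdots a_{n}$ times a generator. Since each $a_{i}^{-1}$ is integral, it is itself a generator. So the $2^{n}$ monomials in the $x_{2i-1}$ are linearly independent in $H^{*}(\Sn,\F_{p})$. For $p>n+1$, Dotto and Le Hung show that this ring is exterior on generators of degrees $1,3,\ldots,2n-1$ \cite{DLH}, extending a result of Kang and Salch at large primes \cite{KS}. The monomials therefore form a basis modulo $p$. As they are integral classes, they form a basis integrally. They come from $\G_{n}$, and restriction to $\Sn$ is injective because $p\nmid n$. This gives the stated isomorphisms.

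The class $x_{1}$ lifts to the sphere, because it is pulled back from the group $\Z_{p}$, which has cohomological dimension one. Let $i\geq2$. We claim that $(\psi-1)f_{i}(X)=0$. This class lies in $\pi_{0}Y^{B\G_{n}}$, where $Y=\Sigma^{2i+2p-3}\ell$, and we may replace $Y$ by a finite Postnikov section. There is then a rational equivalence from $Y$ to a finite sum of spectra $\Sigma^{2i'-1}H\Z_{p}$ with $i'\geq i+p-1>n$. Each component of our class is rationally a multiple of some $\eta_{i'}$, and so vanishes. On the other hand, the Atiyah--Hirzebruch spectral sequence for $Y$ has a torsion-free $E_{2}$-term and collapses rationally. So $\pi_{0}Y^{B\G_{n}}$ is torsion-free, and the claim follows.

Thus $f_{i}(X)$ lifts to $\Sigma^{2i-1}\mathsf{j}$. The fibre of $S_{p}\to\mathsf{j}$ has no homotopy below degree $2p(p-1)-2$ \cite{Rav}. This exceeds the cohomological dimension $n^{2}$, so the class lifts further to the sphere.
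\end{proof}

\section{Chromatic Picard groups at primes $p>n+1$}

By Corollary \ref{cor:reduce} and Proposition \ref{prop:lifts}, we have $H^{*}(B)=\Lambda_{k}(x_{1},x_{3},\ldots,x_{2n-1})$. Let $\Lambda$ be the subalgebra generated by $x_{1},\ldots,x_{2n-3}$, and let $\Lambda^{+}$ be its augmentation ideal. Put $q=2n-2$ and $d=(n-1)^{2}+1$. The following lemma turns the count in Proposition \ref{prop:cells} into a computation of cohomology.

\begin{lemma}\label{lem:module}
Let $N$ be a $B$-module with $H^{s}(N)=0$ for $s>d$. Suppose that $H^{s}(k\otimes_{B}N)$ is one-dimensional if $s\geq0$ and $s\equiv0,1$ modulo $q$, and is zero otherwise. Then $H^{*}(N)$ is a free $\Lambda$-module on two generators, of degrees $0$ and $1$.
\end{lemma}

\begin{proof}
We begin by giving $N$ a cell structure. The fibre of the augmentation $B\to k$ is a finite extension of modules $k[-i]$ with $i>0$. Tensoring with $N$ shows that $H^{*}(N)$ is finite-dimensional, vanishes in negative degrees, and injects into $H^{*}(k\otimes_{B}N)$ in degree zero. Also $H^{0}(N)\neq0$, since otherwise the bar construction would give $H^{0}(k\otimes_{B}N)=0$. So there is a map $B\to N$ hitting the bottom class of $k\otimes_{B}N$.

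Repeating this with the cofibres, we obtain modules $N_{r}$, with $N_{0}=N$, and cofibre sequences
\[
P_{r}\to N_{r}\to N_{r+1}[-q].
\]
Here $k\otimes_{B}N_{r}$ has the same Betti numbers as $k\otimes_{B}N$, and $P_{r}$ has two free cells $m_{r},m_{r}'$, in degrees $0$ and $1$. As $H^{2}(B)=0$, the module $H^{*}(P_{r})$ is free over $H^{*}(B)$ on these cells. Its top degree is $n^{2}+1=d+q+1$. By induction on $r$, every $H^{*}(N_{r})$ vanishes above degree $d$. For degree reasons, the boundary map $\partial\colon H^{s}(N_{r+1})\to H^{s+q+1}(P_{r})$ satisfies
\begin{equation}\label{eq:boundary}
\partial m_{r+1}\equiv u_{r}\,x_{2n-1}m_{r},\qquad\partial m'_{r+1}\equiv u'_{r}\,x_{2n-1}m'_{r}\pmod{\Lambda^{+}H^{*}(P_{r})}
\end{equation}
for some scalars $u_{r},u'_{r}$.

We claim that $u_{r}$ and $u_{r}'$ are non-zero for large $r$. The spectral sequence
\[
\Ext_{H^{*}(B)}(k,k)=k[\xi_{1},\ldots,\xi_{n}]\Rightarrow\Ext_{B}(k,k)
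\]
collapses, because the class $\xi_{i}$ dual to $x_{2i-1}$ has even total degree $2-2i$. So $\Ext_{B}(k,k)$ is a noetherian graded ring, generated over its degree zero part $k[[\xi_{1}]]$ by lifts of $\xi_{2},\ldots,\xi_{n}$. Since $N$ is a finite extension of shifts of $k$, the module $\Ext_{B}(N,k)$ is finitely generated over this ring. It is dual to $H^{*}(k\otimes_{B}N)$, with basis dual to the cells. On it $\xi_{1}$ acts by zero, as each graded piece has dimension at most one, and $\xi_{2},\ldots,\xi_{n-1}$ act by zero for degree reasons. Hence $\xi_{n}m_{r}^{*}$ and $\xi_{n}m_{r}'^{*}$ are non-zero for large $r$.

The fibre $\bar{B}$ of $\xi_{n}\colon k\to k[-q]$ has cohomology $H^{*}(B)/(\Lambda^{+})$. The class $\xi_{n}m_{r}^{*}$ is the obstruction to lifting $m_{r}^{*}\colon N_{r}\to k$ to $\bar{B}$. There is a unique lift on $P_{r}$, and by \eqref{eq:boundary} the obstruction to extending it over the cell $m_{r+1}$ is $u_{r}$, up to a unit. The same holds for $m_{r}'^{*}$ and $u_{r}'$. This proves the claim.

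Consider the map $\epsilon_{r}\colon\Lambda m_{r}\oplus\Lambda m_{r}'\to H^{*}(N_{r})$. If $u_{r}u_{r}'\neq0$, then \eqref{eq:boundary} shows that $m_{r},m_{r}',\partial m_{r+1},\partial m'_{r+1}$ is a $\Lambda$-basis of $H^{*}(P_{r})$. In that case, the long exact sequence shows that $\epsilon_{r}$ is bijective in degrees at most $s$ whenever $\epsilon_{r+1}$ is bijective in degrees at most $s-q$. By induction on $s$, the map $\epsilon_{r}$ is bijective for all large $r$.

We finish by descending induction on $r$. Suppose that $\epsilon_{r+1}$ is bijective. Since $H^{*}(N_{r})$ vanishes above degree $d$, the map $\partial$ is onto in degrees $n^{2}$ and $n^{2}+1$. There the target has dimensions $2$ and $1$, and so does the source, in degrees $d-1$ and $d$. So $\partial$ is injective on $xm_{r+1}$ and $xm'_{r+1}$, where $x=x_{1}x_{3}\cdots x_{2n-3}$. As $x$ annihilates $\Lambda^{+}$, it follows from \eqref{eq:boundary} that $u_{r}u_{r}'\neq0$. Hence $\epsilon_{r}$ is bijective.
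\end{proof}

For $1\leq j\leq p-1$, let $\alpha_{j}\in H^{1}(\G_{n},E_{2j(p-1)})$ be the Bockstein of $v_{1}^{j}$. It detects an element of order $p$ in $\pi_{2j(p-1)-1}S^{0}$, which we denote by the same symbol. Its reduction modulo $p$ is $jv_{1}^{j-1}h_{0}$, where $h_{0}$ is the reduction of $\alpha_{1}$. The class $h_{0}$ is represented by $t_{1}$ and remains non-zero modulo $\fm$ \cite[\S6.3]{Rav}.

\begin{theorem}\label{thm:cohomology}
Let $n\geq3$, $p>n+1$ and $1\leq j\leq p-1$. Then $H^{*}(\G_{n},E_{2j(p-1)})$ is a free module over $\Lambda_{\F_{p}}(x_{1},x_{3},\ldots,x_{2n-3})$ on $\alpha_{j}$.
\end{theorem}

\begin{proof}
Let $N$ be as in Proposition \ref{prop:cells}. By Proposition \ref{prop:duality}, $H^{d-s}(N)$ is dual to $H^{s}(\Sn,E_{2p-2}/p)$. In particular $H^{*}(N)$ vanishes above degree $d$, and Lemma \ref{lem:module} applies. The algebra $\Lambda$ satisfies Poincar\'e duality in dimension $d-1$. So $H^{*}(\Sn,E_{2p-2}/p)$ is also free over $\Lambda$ on generators of degrees $0$ and $1$. The first is $v_{1}$. The second can be taken to be $h_{0}$, which is not a multiple of $x_{1}v_{1}$ because it is non-zero modulo $\fm$.

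By Corollary \ref{cor:reduce}(2) and Galois descent, $H^{*}(\G_{n},E_{2j(p-1)}/p)$ is then free over $\Lambda_{\F_{p}}(x_{1},\ldots,x_{2n-3})$ on $v_{1}^{j}$ and $v_{1}^{j-1}h_{0}$. The central element $1+p$ acts on $E_{2j(p-1)}$ by a scalar which is $1$ modulo $p$ but not modulo $p^{2}$. So the integral cohomology is killed by $p$, and reduction identifies it with the image of the mod $p$ Bockstein. The Bockstein is linear over the integral classes $x_{2i-1}$, sends $v_{1}^{j}$ to $jv_{1}^{j-1}h_{0}$, and kills the latter. The result follows.
\end{proof}

For $I\subset\{1,\ldots,n-1\}$, let $\chi_{I}$ and $x_{I}$ be the products of the classes $\chi_{i}$ and $x_{2i-1}$ with $i\in I$. We put $\deg I=\sum_{i\in I}(2i-1)$. We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $n\geq2$ and $p>n+1$. Then $\kappa_{n}$ is an $\F_{p}$-vector space with a basis indexed by the non-empty sets $I\subset\{1,\ldots,n-1\}$ for which $2p-2$ divides $\deg I$. The sequence
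\[
0\to\kappa_{n}\to\Pic(\Sp_{K(n)})\to\Pic(E_{*}^{\vee}E)\to0
\]
is split exact. The comparison map is an isomorphism if and only if $2p-2>(n-1)^{2}$.
\end{theorem}

\begin{proof}
If $n=2$, there are no such sets, and the statement is contained in \cite{Pst}. Let $n\geq3$.

Mor constructs hypercomplete sheaves of spectra $\cE$ and $\pic(\cE)$ on the pro\'etale classifying site of $\G_{n}$, such that $\Gamma\cE=L_{K(n)}S^{0}$ and $\pi_{0}\Gamma\pic(\cE)=\Pic(\Sp_{K(n)})$. Their descent spectral sequences have continuous cohomology as $E_{2}$-terms, and the first is the $K(n)$-local Adams--Novikov spectral sequence. The group $\kappa_{n}$ is the part of filtration at least two in the second \cite[Theorems A and 4.4]{Mor}.

Let $\cP=\tau_{\geq2}\pic(\cE)$, so that $\kappa_{n}$ is the image of $\pi_{0}\Gamma\cP$ in the Picard group. The kernel of this map is the image of the boundary map from $H^{0}(\G_{n},E_{0}^{\times})=\Z_{p}^{\times}$. This boundary map is zero, because these units come from the $p$-complete sphere. Hence $\kappa_{n}=\pi_{0}\Gamma\cP$.

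The descent spectral sequence of $\cP$ has
\[
E_{2}^{s,t}=H^{s}(\G_{n},E_{t-1})\Rightarrow\pi_{t-s}\Gamma\cP\qquad(t\geq2).
\]
The $E_{2}$-term vanishes unless $s\leq n^{2}$ and $t=2j(p-1)+1$ for some $j\geq1$. In the stems $0$ and $1$ this forces $2j(p-1)\leq n^{2}$, and so $j\leq p-1$. By Theorem \ref{thm:cohomology}, these two stems have a basis consisting of classes $x_{I}\alpha_{j}$.

The homotopy sheaves of $\cP$ are $p$-complete, so $\cP$ is a module over the $p$-completed constant sphere sheaf. Thus $\Gamma\cP$ is a module over $S_{p}^{B\G_{n}}$, compatibly with the Postnikov filtrations. Moreover, the equivalence of sheaves of pointed spaces $\Omega^{\infty+1}\cP\simeq\Omega^{\infty}\tau_{\geq1}\cE$ identifies the two Postnikov towers. It carries the element $\alpha_{j}$ of the sphere to an element of $\pi_{2j(p-1)}\Gamma\cP$ which is killed by $p$ and is detected by $\alpha_{j}$.

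It follows that each $x_{I}\alpha_{j}$ is a permanent cycle, represented by the element $\chi_{I}\alpha_{j}$, and that this element is killed by $p$. So no differential enters or leaves the $0$-stem, and there are no non-trivial extensions in it. The elements
\[
\chi_{I}\alpha_{j}\in\pi_{0}\Gamma\cP,\qquad\deg I=2j(p-1),\quad j\geq1,
\]
therefore form an $\F_{p}$-basis of $\kappa_{n}$.

The comparison map is onto by \cite[Theorem A]{BSSW}. By \eqref{eq:bssw}, its target is the sum of a torsion-free group and a finite group of order prime to $p$. Every abelian extension of such a group by a finite $p$-group splits.

Finally, induction on $m$ shows that the subset sums of $\{1,3,\ldots,2m-1\}$ are all the integers in $[0,m^{2}]$ other than $2$ and $m^{2}-2$. For an odd prime $p$, the number $2p-2$ is neither of these. So $\kappa_{n}\neq0$ exactly when $2p-2\leq(n-1)^{2}$.
\end{proof}

\begin{rem}\label{rem:limit}
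The hypothesis $p>n+1$ cannot be relaxed to $p\geq n+1$. Indeed, $r(2,3)=0$, whereas $\kappa_{2}\cong(\Z/3)^{2}$ at $p=3$ \cite{GHMR}. When $p=n+1$, the proofs of Lemma \ref{lem:strata} and Proposition \ref{prop:absorb}(1) still apply, and so does that of Proposition \ref{prop:absorb}(2) for $j\geq2$. The argument breaks down for $j=1$, where the inequality $j(p-1)>n$ fails. In addition, $\Sn$ then has $p$-torsion, so that Poincar\'e duality and Lemma \ref{lem:module} are unavailable. We do not determine $\kappa_{n}$ for any $p\leq n+1$.
\end{rem}

\end{document}
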